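\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\usepackage[margin=27mm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\bN}{\mathbf N}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{propo}[teo]{Proposition}

\begin{document}

\title[Sharp multiplier theorem and Dunkl translations]{The sharp H\"ormander multiplier theorem\\ and the boundedness of translations\\ for the Dunkl transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

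\begin{abstract}
Let $R$ be a root system in $\RR^N$ with a multiplicity function $k\ge0$, Dunkl measure $dw$, and homogeneous dimension $\bN$. For $1<p<\infty$ and $2\le q<\infty$ we find all $s$ for which H\"ormander's condition in $W^s_q$ controls the norm of a Dunkl multiplier on $L^p(dw)$. If $R$ is irreducible of rank $N$ and $k>0$, the answer is $s>\max(\bN|1/p-1/2|,N/q)$. We also prove that, for every $R$ and $k\geq 0$, the Dunkl translations are uniformly bounded on $L^p(dw)$ for all $1\le p\le\infty$. To this end we compare the Dunkl kernel with the kernels of parabolic subsystems, and show that for crystallographic groups the translation of a point mass is supported in a sum of two adjoint orbits.
\end{abstract}

\maketitle

\section{Introduction and statements of the results}

Fix a normalized root system $R\subset\RR^N$, with reflection group $G$, and a multiplicity function $k\ge0$. Put
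$$dw(\x)=w(\x)\,d\x,\qquad w(\x)=\prod_{\alpha\in R}|\ip{\alpha}{\x}|^{k(\alpha)},\qquad \bN=N+\sum_{\alpha\in R}k(\alpha).$$
With $E$ denoting the Dunkl kernel and $c_k=\int e^{-\|\x\|^2/2}\,dw(\x)$, the Dunkl transform
$$\F f(\xi)=c_k^{-1}\int_{\RR^N}E(-i\xi,\x)f(\x)\,dw(\x)$$
is unitary on $L^2(dw)$. A bounded function $m$ defines the operator $\T_mf=\F^{-1}(m\F f)$. Choose a smooth radial function $\psi$ which equals $1$ for $1/2\le\|\xi\|\le2$ and is supported in $1/4\le\|\xi\|\le4$. We measure the regularity of $m$ by
$$M_{q,s}(m)=\sup_{t>0}\|\psi(\cdot)m(t\cdot)\|_{W^s_q},\qquad \|g\|_{W^s_q}=\|(I-\Delta_{\rm eucl})^{s/2}g\|_{L^q(d\xi)}.$$

The roots with $k(\alpha)>0$ form a root system. Let $R_1,\dots,R_r$ be its irreducible components, $V_i$ the span of $R_i$, and $V_0$ the orthogonal complement of $V_1\oplus\dots\oplus V_r$. Set $R_0=\emptyset$, $N_i=\dim V_i$, $\bN_i=N_i+\sum_{\alpha\in R_i}k(\alpha)$, and
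\begin{equation}\label{eq:index}
s(p,q)=\sum_{i=0}^r\max\Big(\bN_i\Big|\frac1p-\frac12\Big|,\ \frac{N_i}q\Big).
\end{equation}
Our main result is the following.

\begin{teo}\label{teo:main}
Let $1<p<\infty$, $2\le q<\infty$, and $s>0$.
\begin{enumerate}[(A)]
\item If $s>s(p,q)$, then there is $C>0$ such that
\begin{equation}\label{eq:main}
\|\T_mf\|_{L^p(dw)}\le C\,M_{q,s}(m)\|f\|_{L^p(dw)}
\end{equation}
for all bounded $m$ and all $f\in L^2(dw)\cap L^p(dw)$.
\item If $s\le s(p,q)$, then there is no such $C$.
\end{enumerate}
\end{teo}

For an irreducible system of rank $N$ with $k>0$ the condition reads $s>\max(\bN|1/p-1/2|,N/q)$. For instance, H\"ormander's original assumption $q=2$, $s>N/2$, which involves only the Euclidean dimension, gives boundedness on $L^p(dw)$ for $|1/p-1/2|\le N/(2\bN)$.

Dziuba\'nski and Hejna \cite{DH} proved \eqref{eq:main}, weak type $(1,1)$, and boundedness on $H^1$ for $q=2$ and $s>\bN$. Bui \cite{Bui} reached $s>\bN/2$ with $q=\infty$. Recently Chang, Li, Wen, and Wu \cite{CLWW} obtained \eqref{eq:main} and weak type $(1,1)$ for $q=2$ and $s>\bN/2$; see \cite{DHL} for the Hardy spaces. Write $\theta=|1/p-1/2|$. Interpolating the result of \cite{CLWW} with Plancherel's theorem leads to the condition $s>\bN\theta+N(1/q-\theta)_+$. This agrees with \eqref{eq:index} when $\theta\ge1/q$. It is strictly more restrictive when $k\not\equiv0$ and $0<\theta<1/q$, in particular for $q=2$ and every $p\ne2$. For $k\equiv0$ part (A) is the theorem of Calder\'on and Torchinsky \cite{CT}, and part (B) is known as well; see \cite{GHHN}, \cite{Sl}.

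The loss of derivatives in \cite{DH} came from the lack of $L^p$ estimates for the Dunkl translations
$$\tau_\x f(\y)=c_k^{-1}\int_{\RR^N}E(i\xi,\x)E(i\xi,\y)\F f(\xi)\,dw(\xi).$$
Such estimates are known in rank one \cite{R1}, hence for products of rank one systems, and for radial $f$; see \cite{RV}. The general case has been an open problem for every $p\neq2$ (see \cite{DH}, \cite{RV}, \cite{HM}). Our second result solves it. Let $\nu_{\x,\y}$ denote the tempered distribution $f\mapsto\tau_\x f(\y)$.

\begin{teo}\label{teo:translation}
There is $C=C(R,k)$ such that every $\nu_{\x,\y}$ is a compactly supported measure of total variation at most $C$, and
\begin{equation}\label{eq:product}
E(i\xi,\x)E(i\xi,\y)=\int_{\RR^N}E(i\xi,\z)\,d\nu_{\x,\y}(\z).
\end{equation}
Moreover, $\|\tau_\x f\|_{L^p(dw)}\le C\|f\|_{L^p(dw)}$ for all $\x\in\RR^N$, $1\le p\le\infty$, and $f\in\mathcal S(\RR^N)$.
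\end{teo}

Thus the hypothesis of the conditional theorem \cite[Theorem 8.1]{DH} is always satisfied. The proof requires precise information on the support of $\nu_{\x,\y}$. Suppose that $\mathsf K$ is a compact connected Lie group, and that the Lie algebra $\mathfrak t$ of a maximal torus is identified with $\RR^N$ so that the Weyl group is $G$. We then say that $\mathsf K$ \emph{realizes} $G$, and we write $O_\x=\Ad(\mathsf K)\x$.

\begin{teo}\label{teo:support}
If $\mathsf K$ realizes $G$, then for every $k\ge0$ and all $\x,\y\in\RR^N$,
$$\supp\nu_{\x,\y}\subseteq(O_\x+O_\y)\cap\mathfrak t.$$
\end{teo}

For the symmetric group, this says that every point of the support is the spectrum of a sum of two Hermitian matrices with spectra $\x$ and $\y$. Earlier bounds for the support are in \cite[Theorem 5.1]{AAS} and \cite{DH}.

All three theorems rest on Lemma \ref{lem:descent}, which allows an induction on the rank of $R$. Passing to the stabilizer of a point is a familiar idea, both from Harish-Chandra's method of descent and, for Dunkl operators, from the algebraic work \cite{BE}. Here we need a quantitative form of it.

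\section{Preliminaries}

For the basic facts of Dunkl theory see \cite{dJ1}, \cite{R2}, \cite{RV}. We have $\|\alpha\|^2=2$ and $\sigma_\alpha\x=\x-\ip{\alpha}{\x}\alpha$. The rank of $R$ is the dimension of its span. We write $d(\x,\y)=\min_{g\in G}\|g\x-\y\|$ and $\mathcal O(A)=\bigcup_{g\in G}gA$. The Dunkl operators
$$T_\eta f(\xi)=\partial_\eta f(\xi)+\sum_{\alpha\in R}\frac{k(\alpha)}2\ip{\alpha}{\eta}\frac{f(\xi)-f(\sigma_\alpha\xi)}{\ip{\alpha}{\xi}}$$
are skew-symmetric with respect to $dw$. The function $e_\x(\xi)=E(i\xi,\x)$ is entire in both variables, and
\begin{equation}\label{eq:E}
\begin{gathered}
T_\eta e_\x=i\ip{\eta}{\x}e_\x,\qquad e_\x(\sigma_\alpha\xi)=e_{\sigma_\alpha\x}(\xi),\qquad e_\x(t\xi)=e_{t\x}(\xi),\\
|e_\zeta(\xi)|\le\exp(\|\operatorname{Im}\zeta\|\,\|\xi\|)\qquad(\zeta\in\mathbb C^N,\ \xi\in\RR^N).
\end{gathered}
\end{equation}
Deleting the roots of multiplicity zero changes neither $w$ nor $E$. If $R$ is contained in the union of a subspace and its orthogonal complement, then $w$, $E$, $\F$, and $\nu_{\x,\y}$ split as tensor products.

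Put $\gamma=(\bN-N)/2$ and $\Omega(\x)=\prod_{\alpha\in R}(1+|\ip{\alpha}{\x}|)^{k(\alpha)}$. Then
\begin{equation}\label{eq:volume}
w(B(\x,t))\sim t^N\prod_{\alpha\in R}(t+|\ip{\alpha}{\x}|)^{k(\alpha)},\qquad \Omega(\x)\le C\,\Omega(\y)(1+d(\x,\y))^{2\gamma}.
\end{equation}
The Gaussian estimates \cite{ADH} for the heat kernel $h_t(\x,\y)$ imply (see \cite[Section 3.1]{DH})
\begin{equation}\label{eq:L2}
\int_{B(0,t)}|e_\x|^2\,dw\le C_t\,\Omega(\x)^{-1},
\end{equation}
\begin{equation}\label{eq:heat}
\|h_1(\cdot,\y_1)-h_1(\cdot,\y_2)\|_{L^1(dw)}\le C\|\y_1-\y_2\|.
\end{equation}
The support theorem of \cite{DH} states that for $f\in L^2(dw)$,
\begin{equation}\label{eq:DHsupport}
\supp f\subseteq B(0,t)\quad\Longrightarrow\quad\supp\tau_\y f(-\,\cdot)\subseteq\mathcal O(B(\y,t)).
\end{equation}

For $\chi\in\mathcal S(\RR^N)$ define
$$F_\chi(\x,\y,\z)=c_k^{-2}\int\chi\,e_\x e_\y e_{-\z}\,dw .$$
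Then $F_{\chi(\cdot/t)}(\x,\y,\z)=t^{\bN}F_\chi(t\x,t\y,t\z)$ and $\int F_\chi(\x,\y,\cdot)f\,dw=c_k^{-1}\int\chi e_\x e_\y\F f\,dw$. Hence
\begin{equation}\label{eq:approx}
F_{\chi_j}(\x,\y,\cdot)\,dw\to\nu_{\x,\y}\ \text{ in }\mathcal S'\quad\text{if }\chi_j\to1\text{ boundedly a.e.}
\end{equation}
Let $\varphi\in C_c^\infty(B(0,\varepsilon))$. By two applications of \eqref{eq:DHsupport}, the function $F_{\F\varphi}(\x,\y,\z)=c_k^{-1}\tau_\y\tau_\x\varphi(-\z)$ vanishes for $d(\z,\y)>\|\x\|+\varepsilon$. Letting $\varphi$ run through an approximate identity, we get
\begin{equation}\label{eq:rough}
d(\z,\y)\le\|\x\|\quad\text{and}\quad d(\z,\x)\le\|\y\|\qquad\text{for }\z\in\supp\nu_{\x,\y}.
\end{equation}
In particular, each of $\|\x\|,\|\y\|,\|\z\|$ is then at most the sum of the other two.

\section{Properties of the Dunkl kernel}\label{sec:kernel}

\subsection{Comparison with a parabolic subsystem}
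Assume that $R$ spans $\RR^N$. For $\xi_0\ne0$ let $R'=\{\alpha\in R:\ip{\alpha}{\xi_0}=0\}$. This is a root system in $\RR^N$ of smaller rank, possibly empty. The objects attached to $(R',k|_{R'})$ are denoted by $G'$, $w'$, $\Omega'$, $c_k'$, $T'_\eta$, $e'_\x$, $\nu'_{\x,\y}$. The distance $d$ always refers to $G$. The weight
$$\Theta(\x)=\big(\Omega(\x)/\Omega'(\x)\big)^{1/2}=\prod_{\alpha\in R\setminus R'}(1+|\ip{\alpha}{\x}|)^{k(\alpha)/2}$$
is $G'$-invariant. A \emph{patch} is an open ball $U$ centered at $\xi_0$ whose closure meets no hyperplane $\alpha^\perp$ with $\alpha\in R\setminus R'$. It is $G'$-invariant, and $w/w'$ is positive and analytic near $\overline U$. Only finitely many patches will be used, so constants may depend on $U$.

For $\chi\in C_c^\infty(U)$ put
$$I_\chi(\x,\x')=\int\chi\,e_\x\,e'_{-\x'}\,dw',\qquad \|\chi\|_{n,\Lambda}=\max_{0\le l\le n}\Lambda^{-l}\sup_\xi\|\nabla^l\chi(\xi)\|,$$
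where $\nabla^l\chi(\xi)$ is normed as an $l$-linear form.

\begin{lema}\label{lem:descent}
There are $C_0,C_1\ge1$ such that for all integers $n\ge0$, all $\Lambda\ge C_0(n+1)$, and all $\chi\in C_c^\infty(U)$,
$$|I_\chi(\x,\x')|+|I_{\chi w/w'}(\x,\x')|\le \frac{C_1\|\chi\|_{n,\Lambda}}{\Omega(\x)^{1/2}\,\Omega'(\x')^{1/2}}\Big(\frac{C_1\Lambda}{1+d(\x,\x')}\Big)^n.$$
\end{lema}

\begin{proof}
If $a$ is analytic near $\overline U$, then $\|\nabla^la\|\le C_a^{l+1}l!$ on $U$. The Leibniz rule gives
\begin{equation}\label{eq:analytic}
\|a\chi\|_{n,\Lambda}\le C_a\sum_{l\ge0}(C_an/\Lambda)^l\|\chi\|_{n,\Lambda}\le2C_a\|\chi\|_{n,\Lambda}\qquad\text{for }\Lambda\ge2C_an .
\end{equation}
So it is enough to estimate $I_\chi$. Since $w\sim w'$ on $U$, the case $n=0$ follows from the Cauchy--Schwarz inequality and \eqref{eq:L2}, applied to $R$ and to $R'$.

Next we integrate by parts; for a single root system a computation of this kind is used in \cite{CLWW}. Put $D_\alpha\chi(\xi)=\chi(\xi)/\ip{\alpha}{\xi}$ for $\alpha\in R\setminus R'$, and
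$$D_\alpha\chi(\xi)=\frac{\chi(\xi)-\chi(\sigma_\alpha\xi)}{\ip{\alpha}{\xi}}=\int_0^1(\partial_\alpha\chi)(\xi-t\ip{\alpha}{\xi}\alpha)\,dt\qquad\text{for }\alpha\in R'.$$
These operators preserve $C_c^\infty(U)$, and the linear maps $\xi\mapsto\xi-t\ip{\alpha}{\xi}\alpha$ are contractions. With \eqref{eq:analytic} this yields, for $\|\eta\|=1$,
\begin{equation}\label{eq:loss}
\|\partial_\eta\chi\|_{n-1,\Lambda}+\|D_\alpha\chi\|_{n-1,\Lambda}\le C\Lambda\|\chi\|_{n,\Lambda}.
\end{equation}
Write $b_\alpha=k(\alpha)\ip{\alpha}{\eta}/2$. By \eqref{eq:E},
\begin{align*}
i\ip{\eta}{\x}\chi e_\x&=\chi T'_\eta e_\x+\sum_{\alpha\in R\setminus R'}b_\alpha(D_\alpha\chi)(e_\x-e_{\sigma_\alpha\x}),\\
T'_\eta(\chi e'_{-\x'})&=\big(\partial_\eta\chi-i\ip{\eta}{\x'}\chi\big)e'_{-\x'}+\sum_{\alpha\in R'}b_\alpha(D_\alpha\chi)e'_{-\sigma_\alpha\x'}.
\end{align*}
As $T'_\eta$ is skew-symmetric with respect to $dw'$, we obtain
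\begin{align*}
i\ip{\eta}{\x-\x'}I_\chi(\x,\x')={}&-I_{\partial_\eta\chi}(\x,\x')-\sum_{\alpha\in R'}b_\alpha I_{D_\alpha\chi}(\x,\sigma_\alpha\x')\\
&+\sum_{\alpha\in R\setminus R'}b_\alpha\big(I_{D_\alpha\chi}(\x,\x')-I_{D_\alpha\chi}(\sigma_\alpha\x,\x')\big).
\end{align*}
Choose $\eta$ with $\ip{\eta}{\x-\x'}=\|\x-\x'\|\ge d(\x,\x')$. The reflections on the right change none of $\Omega(\x)$, $\Omega'(\x')$, $d(\x,\x')$. So by \eqref{eq:loss} the estimate for $n-1$ implies the estimate for $n$, at the cost of a factor $C\Lambda$ with $C$ independent of $n$.
\end{proof}

Define
$$A_\chi(\x,\x')=(c_k')^{-2}w'(\x')I_\chi(\x,\x'),\qquad B_\chi(\z,\z')=c_k^{-2}\int\chi\,e_{-\z}e'_{\z'}\,dw.$$
Note that $B_\chi(\z,\z')=c_k^{-2}I_{\chi w/w'}(-\z,-\z')$. The inversion formula for $R'$ gives
\begin{equation}\label{eq:expansion}
\chi\,e_\x=\int A_\chi(\x,\x')\,e'_{\x'}\,d\x'.
\end{equation}
For fixed $\chi$ and every $L>0$, Lemma \ref{lem:descent} and \eqref{eq:volume} imply
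\begin{equation}\label{eq:AB}
|A_\chi(\x,\x')|\le\frac{C_L\,\Theta(\x')^{-1}}{(1+d(\x,\x'))^{L}},\qquad
|B_\chi(\z,\z')|\,w(\z)\le\frac{C_L\,\Theta(\z')}{(1+d(\z,\z'))^{L}}.
\end{equation}

\subsection{A pointwise estimate}
For $\xi$ in a fixed annulus, inequality \eqref{eq:pointwise} below is \cite[Proposition 1.2]{CLWW}, where it is proved by means of differential equations. For fixed regular $\xi$ see also \cite{Langen}. Formula \eqref{eq:expansion} gives a short proof of a stronger bound.

\begin{propo}\label{propo:pointwise}
Let $R$ be any root system and $\Pi(\x,\xi)=\prod_{\alpha\in R}(1+|\ip{\alpha}{\x}\ip{\alpha}{\xi}|)^{k(\alpha)/2}$. Then $|e_\x(\xi)|\le C\sum_{g\in G}\Pi(g\x,\xi)^{-1}$ for all $\x,\xi\in\RR^N$. In particular,
\begin{equation}\label{eq:pointwise}
w(\xi)|e_\x(\xi)|^2\le C\,\Omega(\xi)\,\Omega(\x)^{-1}.
\end{equation}
\end{propo}

\begin{proof}
We use induction on the rank, rank zero being trivial. We may assume that $R$ spans $\RR^N$ and, by homogeneity, that $\|\xi\|=1$. By compactness it suffices to treat those $\xi$ for which $\chi(\xi)=1$, with a fixed patch $U$ and a fixed $\chi\in C_c^\infty(U)$. For $g\in G'$ we have $\Pi(g\x',\xi)\le C\Theta(\x')\Pi'(g\x',\xi)$. So \eqref{eq:expansion}, \eqref{eq:AB}, and the induction hypothesis give
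$$|e_\x(\xi)|\le C_L\sum_{g\in G'}\int(1+d(\x,\x'))^{-L}\,\Pi(g\x',\xi)^{-1}\,d\x'.$$
If $h\in G$ satisfies $\|h\x-g\x'\|=d(\x,\x')$, then $\Pi(h\x,\xi)\le C(1+d(\x,\x'))^\gamma\Pi(g\x',\xi)$. Taking $L>N+\gamma$ proves the first claim. The second follows from $(1+|a|)|b|\le(1+|ab|)(1+|b|)$.
\end{proof}

\section{Supports of Dunkl translations -- proof of Theorem \ref{teo:support}}\label{sec:support}

We prove Theorems \ref{teo:translation} and \ref{teo:support} together, by induction on the rank. In rank zero $\nu_{\x,\y}=\delta_{\x+\y}$ and both are clear. Assume that both hold in all smaller ranks, for all multiplicities and all realizing groups. In this section we deduce Theorem \ref{teo:support} in the current rank, and in the next one Theorem \ref{teo:translation}.

Splitting off the orthogonal complement of $R$, we may assume that $R$ spans $\RR^N$. Fix finitely many patches $U_i$ covering $\mathcal A=\{1/2\le\|\xi\|\le2\}$. Let $U$ be one of them, and let $\chi,\tilde\chi\in C_c^\infty(U)$ satisfy $\tilde\chi\chi=\chi$. Expanding $\tilde\chi e_\x$ and $\tilde\chi e_\y$ by \eqref{eq:expansion} and using \eqref{eq:product} for $R'$, we get
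\begin{equation}\label{eq:key}
F_\chi(\x,\y,\z)=\iint A_{\tilde\chi}(\x,\x')A_{\tilde\chi}(\y,\y')\Big(\int B_\chi(\z,\z')\,d\nu'_{\x',\y'}(\z')\Big)d\x'\,d\y'.
\end{equation}

Let $\mathsf K$ realize $G$, and put
$$H=\{(\x,\y,\z)\in\mathfrak t^3:\z\in O_\x+O_\y\}.$$
This is a closed cone, invariant under $G^3$. We use the classical convexity theorem for sums of orbits: \emph{the intersection of $H$ with a product of three closed Weyl chambers is convex} (see \cite{BS}, \cite{Kumar}).

The centralizer $\mathsf L\subset\mathsf K$ of the center $\xi_0$ of $U$ is connected and realizes $G'$. By the induction hypothesis,
\begin{equation}\label{eq:Levi}
\z'\in\supp\nu'_{\x',\y'}\quad\Longrightarrow\quad\z'\in\Ad(\mathsf L)\x'+\Ad(\mathsf L)\y'\quad\Longrightarrow\quad(\x',\y',\z')\in H.
\end{equation}
We shall show that outside $H$ the distribution $\nu_{\x,\y}$ has a density which is analytic along lines in $\mathfrak t^3$, and then that this density vanishes.

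\subsection{Exponential decay outside the cone}
We use Ehrenpreis' cutoffs (see \cite[Section 1.4]{Ho}). Let $\varrho\ge0$ be a smooth function of integral one supported in a small ball about $0$. Let $\varrho_n$ be the $n$-fold Euclidean convolution power of $n^N\varrho(n\,\cdot)$; it is supported in the same ball. The Euclidean convolution of $\varrho_n$ with a function bounded by $1$ has $\|\cdot\|_{n,Cn}\le1$, because each derivative can be put on a different factor.

Regularizing fixed cutoffs in this way, we obtain for every $n\ge1$ functions $\phi_n\in C_c^\infty(B(0,2))$ and $\chi_{i,n},\tilde\chi_{i,n}\in C_c^\infty(U_i)$, all with $\|\cdot\|_{n,Cn}\le1$, such that
$$\phi_n=1\text{ on }B(0,1),\qquad \sum_i\chi_{i,n}=1\text{ on }\mathcal A,\qquad\tilde\chi_{i,n}\chi_{i,n}=\chi_{i,n}.$$
The function $\psi_n=\phi_{2n}-\phi_n(2\,\cdot)$ is supported in $\mathcal A$.

\begin{lema}\label{lem:decay}
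There are $C_2,C,c>0$ such that $|F_{\psi_n}(P)|\le Ce^{-cn}$ for all $n\ge1$ and all $P\in\mathfrak t^3$ with $\dist(P,H)\ge C_2n$.
\end{lema}

\begin{proof}
We may assume that $n\ge b:=N+\gamma+1$. Apply \eqref{eq:key} to $\chi=\psi_n\chi_{i,n}$ and $\tilde\chi=\tilde\chi_{i,n}$. Both have $\|\cdot\|_{n,\Lambda}\le2$ for $\Lambda=C'n$, if $C'$ is a large constant. Use Lemma \ref{lem:descent} with the exponents $0$ and $n$, together with \eqref{eq:volume}. It shows that each of the three kernels in \eqref{eq:key} is bounded by
$$C(1+t)^\gamma\min\Big(1,\frac{C_1\Lambda}{1+t}\Big)^n\le\frac{C(C_1\Lambda)^b}{(1+t)^{N+1}}\min\Big(1,\frac{C_1\Lambda}{1+t}\Big)^{n-b},$$
where $t$ is $d(\x,\x')$, $d(\y,\y')$, or $d(\z,\z')$, respectively. By \eqref{eq:Levi} and the invariance of $H$, the sum of these three distances is at least $\dist(P,H)$, where $P=(\x,\y,\z)$. If $C_2=6C_1C'$, one of them is at least $2C_1\Lambda$. The measures $\nu'_{\x',\y'}$ are uniformly bounded, so $|F_\chi(P)|\le Cn^{3b}2^{-n}$. Now sum over $i$.
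\end{proof}

\subsection{Analytic continuation}
Fix $\varepsilon>0$ and let $D_\varepsilon=\{P:\dist(P,H)>\varepsilon\}$. Choose $j_0\geq 1$ with $2^{j_0}\varepsilon\ge C_2$, and put $n_j=2^{j-j_0}$. The series
$$\phi_1(2^{1-j_0}\xi)+\sum_{j\ge j_0}\psi_{n_j}(2^{-j}\xi)$$
telescopes and converges boundedly to $1$. Set
$$K_j(P)=2^{j\bN}F_{\psi_{n_j}}(2^jP),\qquad K=F_{\phi_1(2^{1-j_0}\cdot)}+\sum_{j\ge j_0}K_j .$$
By Lemma \ref{lem:decay}, $|K_j|\le C\exp(-c2^j)$ on $D_\varepsilon$, with constants depending on $\varepsilon$. So $K$ is continuous on $D_\varepsilon$, and by \eqref{eq:approx},
\begin{equation}\label{eq:density}
\nu_{\x,\y}=K(\x,\y,\cdot)\,dw\quad\text{on the open set }\{\z:(\x,\y,\z)\in D_\varepsilon\}.
\end{equation}

We claim that $K$ is real analytic along lines. Let $P+tv\in D_\varepsilon$ for all $t$ in a compact interval $J$. By \eqref{eq:E}, the function $t\mapsto K_j(P+tv)$ is entire and bounded by $C2^{j\bN}\exp(C2^j|\operatorname{Im}t|)$. Thus
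$$\log|K_j(P+tv)|-C2^j|\operatorname{Im}t|-\log(C2^{j\bN})$$
is subharmonic and nonpositive in the upper and lower half-planes. For large $j$ it is at most $-c2^j$ on $J$. In the disc with diameter $J$ the harmonic measure of $J$ is at least $1/2$, so there
$$|K_j(P+tv)|\le C2^{j\bN}\exp\big(C2^j|\operatorname{Im}t|-c2^{j-1}\big).$$
Hence the series converges uniformly in a complex neighborhood of each interior point of $J$. This proves the claim.

Now let $P=(\x,\y,\z)\notin H$, and let $\mathcal C$ be a product of closed chambers containing $P$. By convexity there is a linear functional $l$ with $l\le0$ on $H\cap\mathcal C$ and $l(P)>0$. One of the points $(\x,0,0)$, $(0,\y,0)$, $(0,0,\z)$, call it $P_0$, satisfies $l(P_0)>0$. The segment $[P_0,P]$ lies in $\mathcal C\cap\{l>0\}$, so it misses $H$. Therefore, for some $\varepsilon>0$, all the segments $[P_0,P_1]$ with $P_1$ close to $P$ lie in $D_\varepsilon$.

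Near $P_0$ one of the three norms exceeds the sum of the other two. So $K=0$ there, by \eqref{eq:rough} and \eqref{eq:density}. By analyticity, $K(P_1)=0$ for all $P_1$ close to $P$. Hence $\z\notin\supp\nu_{\x,\y}$, which completes the inductive step for Theorem \ref{teo:support}. \qed

\section{Boundedness of Dunkl translations -- proof of Theorem \ref{teo:translation}}

We continue the induction. After deleting the roots of multiplicity zero and splitting into tensor factors, we may assume that \emph{$R$ is irreducible, spans $\RR^N$, and $k>0$.}

\subsection{An inequality for the weights}
In view of \eqref{eq:AB} and \eqref{eq:key}, we have to compare $\Theta(\z')$ with $\Theta(\x')\Theta(\y')$. Part (a) below bounds each dyadic piece of $\nu_{\x,\y}$, and part (b) allows us to sum the pieces. For $\mu\ge1$, call a pair $(\x,\y)$ \emph{$\mu$-separated} if none of the numbers $|\ip{\alpha}{\x}|$, $|\ip{\alpha}{\y}|$, $\alpha\in R$, lies in $(1/\mu,\mu)$.

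\begin{propo}\label{propo:weights}
For each patch there are $C>0$ and $0<\kappa\le1$ with the following properties.
\begin{enumerate}[(a)]
\item If $\z'\in\supp\nu'_{\x',\y'}$, then $\Theta(\z')\le C\,\Theta(\x')\Theta(\y')$.
\item If $(\x,\y)$ is $\mu$-separated, then at least one of the following holds:
\begin{enumerate}[(i)]
\item $\supp\nu_{\x,\y}$ lies within distance $C/\mu$ of a union of at most $|G|$ affine hyperplanes;
\item for all $\x',\y'$ and all $\z'\in\supp\nu'_{\x',\y'}$,
$$\Theta(\z')\le C(\rho/\mu)^\kappa\,\Theta(\x')\Theta(\y'),\qquad\text{where }\rho=1+d(\x,\x')+d(\y,\y').$$
\end{enumerate}
\end{enumerate}
\end{propo}

\begin{proof}
For $S\subseteq R$ let $n_S(\x,t)=\#\{\alpha\in S\setminus R':|\ip{\alpha}{\x}|>t\}$. Given $\z'\in\supp\nu'_{\x',\y'}$, put
$$\delta_S(t)=n_S(\x',t)+n_S(\y',t)-n_S(\z',2t),\qquad\delta(t)=\frac12\sum_Sk_S\,\delta_S(t).$$
The sum runs over the $G$-orbits $S\subseteq R$, and $k_S>0$ is the value of $k$ on $S$. The function $\delta$ is uniformly bounded, and
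\begin{equation}\label{eq:log}
\log\frac{\Theta(\x')\Theta(\y')}{\Theta(\z')}=\int_1^\infty\delta(t)\,\frac{dt}t+O(1).
\end{equation}

\smallskip
\emph{Crystallographic groups, part} (a). Fix an orbit $S$. Passing to the dual root system if necessary, we can realize $G$ by a simply connected compact simple group whose short roots are the elements of $S$. (If there is one root length, all roots are called short.) Let $\pi$ be the irreducible unitary representation whose highest weight is the highest short root. Its nonzero weights are the elements of $S$, each with multiplicity one.

The range of $d\pi(\xi_0)$ is $\mathsf L$-invariant. For $l\in\mathsf L$, the singular values of $d\pi(\Ad(l)\x')$ on this range are $|\ip{\alpha}{\x'}|$, $\alpha\in S\setminus R'$. By \eqref{eq:Levi},
\begin{equation}\label{eq:sum}
\z'=\Ad(l_1)\x'+\Ad(l_2)\y'\qquad\text{for some }l_1,l_2\in\mathsf L .
\end{equation}
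If two matrices have $a$ and $b$ singular values greater than $t$, then their sum has at most $a+b$ singular values greater than $2t$. Hence $\delta_S(t)\ge0$ for every $S$ and $t$, and (a) follows from \eqref{eq:log}.

\smallskip
\emph{Crystallographic groups, part} (b). Fix one group $\mathsf K$ realizing $G$, and an $\Ad$-invariant inner product on its Lie algebra which extends that of $\mathfrak t$. Let $\mathfrak l$ be the Lie algebra of $\mathsf L$, and let $\mathfrak m=\mathfrak l^\perp$. For $X\in\mathfrak l$ let $\rk X$ be the rank of $\ad X$ on $\mathfrak m$. This function is subadditive and $\Ad(\mathsf L)$-invariant. On $\mathfrak t$ it counts the roots in $R\setminus R'$ which do not vanish at $X$.

Let $\x_0$ be the orthogonal projection of $\x$ onto the intersection of the hyperplanes $\alpha^\perp$ with $|\ip{\alpha}{\x}|\le1/\mu$. Then
\begin{equation}\label{eq:x0}
\|\x-\x_0\|\le C/\mu,\qquad\text{and}\qquad|\ip{\alpha}{\x}|\ge\mu\ \text{ whenever }\ip{\alpha}{\x_0}\ne0 .
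\end{equation}
Define $\y_0$ in the same way. We distinguish two cases.

\emph{Case 1: there are $g,h\in G$, $X_0\in\Ad(\mathsf L)g\x_0$, and $Y_0\in\Ad(\mathsf L)h\y_0$ with $\rk(X_0+Y_0)=\rk X_0+\rk Y_0$.} The linear map
$$\mathfrak m\ni Z\longmapsto([Z,X_0],[Z,Y_0])\in[\mathfrak m,X_0]\times[\mathfrak m,Y_0]$$
has rank at least $\rk(X_0+Y_0)$, so it is onto. It follows that
$$\mathsf K\times\mathsf L\times\mathsf L\ni(u,l_1,l_2)\longmapsto(\Ad(ul_1)X_0,\Ad(ul_2)Y_0)\in O_{\x_0}\times O_{\y_0}$$
is a submersion at the identity, and its image has nonempty interior. For $(X,Y)$ in the image, $X+Y$ is conjugate to a point $\z\in\mathfrak t$ with $\ip{\z}{\xi_0}=\ip{X_0+Y_0}{\xi_0}=:\beta$, because $\Ad(\mathsf L)$ fixes $\xi_0$.

By Chevalley's theorem, $\mathsf q(\z)=\prod_{\sigma\in G}(\ip{\z}{\sigma\xi_0}-\beta)$ extends to an $\Ad(\mathsf K)$-invariant polynomial. The analytic function $\mathsf q(X+Y)$ vanishes on an open subset of the connected manifold $O_{\x_0}\times O_{\y_0}$, and hence everywhere on it.

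By Theorem \ref{teo:support} and \eqref{eq:x0}, each $\z\in\supp\nu_{\x,\y}$ is within $C/\mu$ of $O_{\x_0}+O_{\y_0}$. So it is within $C/\mu$ of an orbit $O_{\z_0}$ with $\z_0\in\mathfrak t$ and $\mathsf q(\z_0)=0$. The standard identity $\dist(\z,O_{\z_0})=d(\z,\z_0)$ now gives (i).

\emph{Case 2: $\rk(X_0+Y_0)<\rk X_0+\rk Y_0$ for all such $g,h,X_0,Y_0$.} Given $\z'\in\supp\nu'_{\x',\y'}$, take $l_1,l_2$ as in \eqref{eq:sum}. Choose $g,h\in G$ with $\|\x'-g\x\|=d(\x,\x')$ and $\|\y'-h\y\|=d(\y,\y')$. Put $X_0=\Ad(l_1)g\x_0$ and $Y_0=\Ad(l_2)h\y_0$. Then $\|\z'-X_0-Y_0\|\le C\rho$.

The singular values of $\ad\z'$ on $\mathfrak m$ are fixed positive multiples of $|\ip{\alpha}{\z'}|$, $\alpha\in R\setminus R'$. Hence, if $C_3$ is large and $C_3\rho\le t<\mu/2$,
$$n_R(\z',2t)\le\rk(X_0+Y_0)<\rk X_0+\rk Y_0\le n_R(\x',t)+n_R(\y',t).$$
The last inequality holds because $\ip{\alpha}{g\x_0}\ne0$ implies $|\ip{\alpha}{\x'}|\ge\mu-\sqrt2\rho>t$, and similarly for $\y'$. For these $t$ we thus have $\sum_S\delta_S(t)\ge1$. As every $\delta_S$ is nonnegative, $\delta(t)\ge\frac12\min_Sk_S$. Now \eqref{eq:log} gives (ii).

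\smallskip
\emph{Noncrystallographic groups.} Here $G$ is of type $H_3$, $H_4$, or $I_2(n)$ with $n=5$ or $n\ge7$. We claim that for every $v\ne0$,
\begin{equation}\label{eq:half}
\sum_{\alpha\in R\setminus R',\ \alpha\perp v}k(\alpha)<\frac12\sum_{\alpha\in R\setminus R'}k(\alpha).
\end{equation}
We count the mirrors $\alpha^\perp$.
\begin{itemize}
\item For $I_2(n)$, each of $v$ and $\xi_0$ lies on at most one mirror, while each orbit of mirrors has at least four elements.
\item For $H_4$, $k$ is constant and there are $60$ mirrors. At most $15$ contain a given line, and $15<45/2$.
\item For $H_3$, $k$ is constant and there are $15$ mirrors. A line lies on $5$ of them if it is a fivefold axis, and on at most $3$ otherwise. Any two fivefold axes lie on a common mirror. So \eqref{eq:half} follows from $4<10/2$ if $\xi_0$ is on a fivefold axis, and from $5<12/2$ if it is not.
\end{itemize}

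By symmetry assume $\|\x'\|\le\|\y'\|$. By \eqref{eq:rough} for $R'$, there is $g\in G'$ with $\|\z'-g\y'\|\le\|\x'\|$. Hence $\delta(t)\ge0$ for $t\ge\sqrt2\|\x'\|$. If $t\le c\|\x'\|$ with $c$ small, then the roots with $|\ip{\alpha}{\x'}|\le t$ do not span $\RR^N$, and the same is true for $\y'$. For such $t$, \eqref{eq:half} gives $\delta(t)\ge\kappa$ with a fixed $\kappa>0$. By \eqref{eq:log},
$$\Theta(\z')\le C\big(1+\min(\|\x'\|,\|\y'\|)\big)^{-\kappa}\Theta(\x')\Theta(\y'),$$
which proves (a).

Let $(\x,\y)$ be $\mu$-separated. Then either $\min(\|\x\|,\|\y\|)\le C/\mu$ or $\min(\|\x\|,\|\y\|)\ge\mu/\sqrt2$. In the first case (i) follows from \eqref{eq:rough}. In the second, $\rho\,(1+\min(\|\x'\|,\|\y'\|))\ge\mu/\sqrt2$, and (ii) follows.
\end{proof}

\subsection{Summation of the dyadic pieces}
Fix a smooth radial function $\phi$ supported in $\mathcal A$, with $\sum_{j\in\mathbb Z}\phi(2^{-j}\xi)=1$ for $\xi\ne0$. Write it as a finite sum of smooth functions $\chi$ supported in patches. By \eqref{eq:key}, \eqref{eq:AB}, and the uniform bound for $\nu'_{\x',\y'}$, for every Borel set $\Sigma$ and every $L$,
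\begin{equation}\label{eq:piece}
\int_\Sigma|F_\chi(\x,\y,\z)|\,dw(\z)\le C_L\iint\rho^{-L}\sup_{\z'}\Big\{\frac{\Theta(\z')}{\Theta(\x')\Theta(\y')}\int_\Sigma\frac{d\z}{(1+d(\z,\z'))^{L}}\Big\}\,d\x'\,d\y'.
\end{equation}
Here $\z'$ runs over $\supp\nu'_{\x',\y'}$, and $\rho$ is as in Proposition \ref{propo:weights}.

Let $(\x,\y)$ be $\mu$-separated, let $\Sigma=\supp\nu_{\x,\y}$, and let $L$ be large. If (i) holds, the inner integral is at most $C/\mu$, and the quotient of weights is bounded by (a). If (ii) holds, the inner integral is bounded, and the quotient is at most $C(\rho/\mu)^\kappa$. Summing over the patches, we obtain
\begin{equation}\label{eq:gain}
\int_{\supp\nu_{\x,\y}}|F_\phi(\x,\y,\z)|\,dw(\z)\le C\mu^{-\kappa}.
\end{equation}

Now fix $\x,\y$ lying on no mirror, and put $f_j(\z)=2^{j\bN}F_\phi(2^j\x,2^j\y,2^j\z)$. We first check that $\sum_{j\in\mathbb Z}f_j$ converges in $L^1_{\rm loc}(dw)$. For $j\le0$ we have $\|f_j\|_\infty\le C2^{j\bN}$. For $j>0$, apply \eqref{eq:piece} to the pair $(2^j\x,2^j\y)$ with $\Sigma=\RR^N$. Let $\gamma_0=\frac12\sum_{\alpha\in R\setminus R'}k(\alpha)>0$. With constants depending on $\x,\y$,
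$$\Theta(\x'),\,\Theta(\y')\ge c(2^j/\rho)^{\gamma_0},\qquad\Theta(\z')\le C(1+\|\x'\|+\|\y'\|)^{\gamma_0}\le C(2^j\rho)^{\gamma_0}.$$
So each patch contributes at most $C_{\x,\y}2^{-j\gamma_0}$ to $\|f_j\|_{L^1(dw)}$. This proves the convergence, and by \eqref{eq:approx} we have $\nu_{\x,\y}=(\sum_jf_j)\,dw$.

Let $\mathcal J$ be the set of the numbers $-\log_2|\ip{\alpha}{\x}|$ and $-\log_2|\ip{\alpha}{\y}|$, $\alpha\in R$. It has at most $|R|$ elements, and the pair $(2^j\x,2^j\y)$ is $2^{\dist(j,\mathcal J)}$-separated. Moreover, $\supp\nu_{2^j\x,2^j\y}=2^j\supp\nu_{\x,\y}$. By \eqref{eq:gain},
$$\|\nu_{\x,\y}\|\le\sum_{j\in\mathbb Z}\int_{\supp\nu_{\x,\y}}|f_j|\,dw\le C\sum_{j\in\mathbb Z}2^{-\kappa\dist(j,\mathcal J)}\le C,$$
with $C$ independent of $\x$ and $\y$.

Thus $|\tau_\x f(\y)|\le C\|f\|_\infty$ for $f\in\mathcal S(\RR^N)$, and by continuity this holds for all $\x,\y$. So every $\nu_{\x,\y}$ is a measure of total variation at most $C$. Its support is compact by \eqref{eq:rough}. Inserting the inversion formula for $f$ into $\int f\,d\nu_{\x,\y}=\tau_\x f(\y)$ gives \eqref{eq:product}. Finally, the identity $\int(\tau_\x f)g\,dw=\int f\,(\tau_{-\x}g)\,dw$ gives the bound on $L^1(dw)$. Interpolation with the $L^2(dw)$ bound and duality give the remaining $p$. This closes the induction, and Theorems \ref{teo:translation} and \ref{teo:support} are proved. \qed

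\section{Consequences of Theorem \ref{teo:translation}}

From now on $R$ and $k\ge0$ are arbitrary, and $\|\cdot\|_p$ is the norm of $L^p(dw)$. The Dunkl convolution is $f*g=c_k\F^{-1}(\F f\,\F g)=\int f(\y)\,\tau_{-\y}g\,dw(\y)$.

\begin{coro}\label{coro:Young}
\begin{enumerate}[(a)]
\item If $1\le p,q,r\le\infty$ and $1/p+1/q=1+1/r$, then $\|f*g\|_r\le C\|f\|_p\|g\|_q$ for $f,g\in\mathcal S(\RR^N)$.
\item $\T_m$ is bounded on $L^1(dw)$ if and only if $m=\int e_{-\y}\,d\sigma(\y)$ a.e.\ for a finite complex measure $\sigma$.
\end{enumerate}
\end{coro}

\begin{proof}
For fixed $g$, the cases $p=1$ and $r=\infty$ of (a) follow from Theorem \ref{teo:translation} and the inequalities of Minkowski and H\"older. Interpolation gives the rest.

If $m$ has the form in (b), then $\T_mf=\int\tau_{-\y}f\,d\sigma(\y)$, so $\T_m$ is bounded on $L^1(dw)$. Conversely, if $\T_m$ is bounded on $L^1(dw)$, then the measures $c_k^{-1}\F^{-1}(me^{-t\|\cdot\|^2})\,dw$ are uniformly bounded. Any weak-$*$ limit point as $t\to0$ is a suitable $\sigma$.
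\end{proof}

\begin{coro}\label{coro:kernels}
There is an integer $J\ge0$ such that for every $a\in C_c^\infty(B(0,4))$ the integral kernel $K_a$ of $\T_a$ satisfies
\begin{gather*}
\int_{d(\x,\y)>t}|K_a(\x,\y)|\,dw(\x)\le Ct^{-1}\|a\|_{C^J},\\
\|K_a(\cdot,\y_1)-K_a(\cdot,\y_2)\|_1\le C\|\y_1-\y_2\|\,\|a\|_{C^J}.
\end{gather*}
\end{coro}

\begin{proof}
We argue as in \cite[Section 8]{DH}. Put $\tilde a(\xi)=e^{\|\xi\|^2}a(\xi)$. Since $\F^{-1}$ is continuous on $\mathcal S(\RR^N)$, for some $J$ we have $\|(1+\|\cdot\|)\F^{-1}a\|_1+\|\F^{-1}\tilde a\|_1\le C\|a\|_{C^J}$. Now $K_a(\cdot,\y)=c_k^{-1}\tau_{-\y}\F^{-1}a$. By \eqref{eq:DHsupport}, the part of $\F^{-1}a$ in $B(0,t)$ does not contribute to the first integral, and Theorem \ref{teo:translation} applies to the rest. The second estimate follows from $K_a(\cdot,\y)=\T_{\tilde a}h_1(\cdot,\y)$, Corollary \ref{coro:Young}, and \eqref{eq:heat}.
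\end{proof}

\section{Multipliers}

In this section we estimate a multiplier at a single scale. The index \eqref{eq:index} comes from the following lemma.

\begin{lema}\label{lem:BL}
Let $a\ge0$ and $\varepsilon>0$. For every ball $B=B(\y,\lambda)$ with $\lambda\ge1$,
$$\int_B\Big(\frac{w(B)}{\Omega(\x)}\Big)^a\,d\x\le C\lambda^{\varepsilon+\sum_i\max(\bN_ia,\ N_i(1+a))}.$$
\end{lema}

\begin{proof}
By \eqref{eq:volume}, the integrand is at most
$$C\lambda^{Na}\prod_{\alpha\in R}\Big(1+\frac\lambda{1+|\ip{\alpha}{\x}|}\Big)^{ak(\alpha)}.$$
This function splits over the spaces $V_i$, and $B$ is contained in a product of balls of radius $\lambda$. The factor $V_0$ is trivial. So we may assume that $R$ is irreducible, spans $\RR^N$, and $k>0$.

Put $u_\alpha=\alpha/\sqrt2$ and $c_\alpha=Nk(\alpha)/(2\gamma)$. The symmetric operator $\sum_\alpha c_\alpha u_\alpha\otimes u_\alpha$ commutes with $G$ and has trace $N$, so it is the identity. Under this condition the geometric Brascamp--Lieb inequality \cite{Ball} states that
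$$\int_{\RR^N}\prod_\alpha f_\alpha(\ip{u_\alpha}{\x})^{c_\alpha}\,d\x\le\prod_\alpha\Big(\int_\RR f_\alpha\Big)^{c_\alpha}\qquad\text{for }f_\alpha\ge0 .$$
Let $f_\alpha(t)=(1+\lambda/(1+|t|))^{2\gamma a/N}$ for $|t-\ip{u_\alpha}{\y}|\le\lambda$, and $f_\alpha(t)=0$ otherwise. Then $\int f_\alpha\le C\lambda^{\max(1,2\gamma a/N)}\log(2\lambda)$. Since $\sum_\alpha c_\alpha=N$, the lemma follows.
\end{proof}

The next proof follows the restriction argument of Fefferman and Stein \cite{Fe}.

\begin{propo}\label{propo:single}
Let $1<p\le2\le q<\infty$, $\theta=1/p-1/2<1/q$, and $\varepsilon>0$. Suppose that $u\in\mathcal S(\RR^N)$ has Euclidean Fourier transform supported in $B(0,\lambda)$, where $\lambda\ge1$. Then
$$\|\T_{\psi u}f\|_p\le C\lambda^{s(p,q)+\varepsilon}\|u\|_{L^q(d\xi)}\|f\|_p .$$
\end{propo}

\begin{proof}
Fix $\eta\in\mathcal S(\RR^N)$ with no zeros on $\supp\psi$, whose Euclidean Fourier transform is supported in $B(0,1)$. The operator $\T_{\psi/\eta}$ is bounded on $L^p(dw)$ by Corollary \ref{coro:Young}, so it suffices to estimate $\T_{\eta u}$.

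By the Paley--Wiener theorem \cite{dJ2}, the smooth functions supported in a given ball about $0$ have the same image under the Dunkl transform as under the Euclidean Fourier transform. Hence $\F^{-1}(\eta u)$ is supported in $B(0,2\lambda)$. By \eqref{eq:DHsupport}, the kernel of $\T_{\eta u}$ vanishes for $d(\x,\y)>2\lambda$. Tile $\RR^N$ by cubes of diameter $\lambda$. The orbits of their $2\lambda$-neighborhoods have bounded overlap, so we may assume that $f$ is supported in a ball $B$ of radius $\lambda$.

Let $1/r=1/2+1/q$ and $1/r'=1/2-1/q$. By H\"older's inequality and Plancherel's theorem,
$$\|\T_{\eta u}f\|_p\le Cw(B)^\theta\|\eta u\,\F f\|_2\le Cw(B)^\theta\|u\|_{L^q(d\xi)}\|\eta w^{1/2}\F f\|_{L^{r'}(d\xi)}.$$
The map $g\mapsto\eta w^{1/2}\F(\Omega^{-1/2}g)$ is bounded from $L^2(\Omega^{-1}dw)$ to $L^2(d\xi)$. By \eqref{eq:pointwise} it is also bounded from $L^1(\Omega^{-1}dw)$ to $L^\infty$. Let $1/b=1/q-\theta$, so that $1/r=1/p+1/b$. The Riesz--Thorin theorem, H\"older's inequality, and $w\le\Omega$ give
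$$\|\eta w^{1/2}\F f\|_{L^{r'}(d\xi)}\le C\|\Omega^{-1/q}f\|_r\le C\|f\|_p\Big(\int_B\Omega(\x)^{-\theta b}\,d\x\Big)^{1/b}.$$
It remains to apply Lemma \ref{lem:BL} with $a=\theta b$, noting that $(1+a)/b=1/q$.
\end{proof}

\section{Proof of Theorem \ref{teo:main} (A)}

We combine the scales by a Calder\'on--Zygmund decomposition in $L^p$; for the Euclidean case compare \cite{Ca}, \cite{Se}.

We begin with some reductions. Since $s>s(p,q)\ge N/q$, we have $\|m\|_\infty\le CM_{q,s}(m)$, which settles $p=2$. The transpose of $\T_m$ is $\T_m$ conjugated by $\x\mapsto-\x$, so we may assume $p<2$. Put $\theta=1/p-1/2$.

If $1/q\le\theta$, then $s(p,q)=\bN\theta=s(p,1/\theta)$. Choose $q_1\in(2,1/\theta)$ so close to $1/\theta$ that $s>s(p,q_1)$. As $\psi$ has compact support, $M_{q_1,s}(m)\le CM_{q,s}(m)$. So we may assume $\theta<1/q$. This inequality and $s>s(p,q)$ persist when $p$ is slightly decreased. By the Marcinkiewicz theorem it is therefore enough to prove weak type $(p,p)$. We normalize $M_{q,s}(m)=1$.

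Let $m_\ell=\phi(\cdot)m(2^\ell\cdot)$ for $\ell\in\mathbb Z$. Its Euclidean Littlewood--Paley decomposition $m_\ell=\sum_{j\ge0}m_{\ell,j}$ consists of Schwartz functions with Fourier transforms supported in $B(0,2^{j+1})$, and $\|m_{\ell,j}\|_{L^q(d\xi)}\le C2^{-js}$. By Bernstein's inequalities,
\begin{equation}\label{eq:Bernstein}
\|m_{\ell,j}\|_\infty\le C2^{-j(s-N/q)},\qquad\|\psi^2m_{\ell,j}\|_{C^J}\le C2^{jJ}.
\end{equation}
Let $S_{\ell,j}$ and $\Psi_\ell$ be the operators with the multipliers $(\psi^2m_{\ell,j})(2^{-\ell}\xi)$ and $\psi(2^{-\ell}\xi)$. Then $\T_m=\sum_{\ell,j}S_{\ell,j}$, and by \eqref{eq:Bernstein} the series converges strongly and unconditionally on $L^2(dw)$.

The inequality $\|\sum_\ell\Psi_\ell g_\ell\|_p\le C(\sum_\ell\|g_\ell\|_p^p)^{1/p}$ holds for $p=1$ by Corollary \ref{coro:Young} and for $p=2$ by Plancherel's theorem. So it holds for $1\le p\le2$. Combining it with Proposition \ref{propo:single} and scaling, we find $\varepsilon>0$ such that
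\begin{equation}\label{eq:vector}
\Big\|\sum_\ell S_{\ell,j}g_\ell\Big\|_p\le C2^{-\varepsilon j}\Big(\sum_\ell\|g_\ell\|_p^p\Big)^{1/p}.
\end{equation}

Let $f\in L^p(dw)\cap L^2(dw)$ and $t>0$. Consider the maximal dyadic cubes $Q$ on which the $dw$-average of $|f|^p$ exceeds $t^p$. Since $dw$ is doubling, they yield a decomposition $f=g+b$, $b=\sum_Qb_Q$, with $\supp b_Q\subseteq Q$, $\int b_Q\,dw=0$, and
$$|g|\le Ct,\quad\|g\|_p+\|b\|_p\le C\|f\|_p,\quad\|b_Q\|_1\le Ct\,w(Q),\quad\sum_Qw(Q)\le t^{-p}\|f\|_p^p.$$
We have $\|\T_mg\|_2^2\le Ct^{2-p}\|f\|_p^p$. If $Q^*$ is the double of $Q$, the set $\mathcal E=\bigcup_Q\mathcal O(Q^*)$ satisfies $w(\mathcal E)\le Ct^{-p}\|f\|_p^p$.

Let $2^{-n(Q)}$ be the side length of $Q$, and put $b^{(n)}=\sum_{n(Q)=n}b_Q$. Split $\T_mb=b_{\rm I}+b_{\rm II}$, where
$$b_{\rm I}=\sum_{j\ge0}\ \sum_{|i|\le(J+1)j}\ \sum_\ell S_{\ell,j}b^{(\ell+i)},\qquad b_{\rm II}=\sum_{j\ge0}\sum_Q\ \sum_{|\ell-n(Q)|>(J+1)j}S_{\ell,j}b_Q .$$
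The functions $b^{(n)}$ live on disjoint sets, so \eqref{eq:vector} gives
$$\|b_{\rm I}\|_p\le C\sum_{j\geq 0}(1+j)2^{-\varepsilon j}\|b\|_p\le C\|f\|_p.$$
By Corollary \ref{coro:kernels}, \eqref{eq:Bernstein}, and scaling,
$$\int_{\RR^N\setminus\mathcal E}|S_{\ell,j}b_Q|\,dw\le C2^{jJ}2^{-|\ell-n(Q)|}\|b_Q\|_1.$$
Here we use the first kernel estimate for $\ell>n(Q)$, and the second one together with $\int b_Q\,dw=0$ for $\ell\le n(Q)$. Summing, we get $\int_{\RR^N\setminus\mathcal E}|b_{\rm II}|\,dw\le Ct^{1-p}\|f\|_p^p$. Chebyshev's inequality now yields $w(\{|\T_mf|>t\})\le Ct^{-p}\|f\|_p^p$. \qed

\section{Proof of Theorem \ref{teo:main} (B)}

It suffices to consider $s=s(p,q)$ and $p\le2$. Put $\theta=1/p-1/2$. All the multipliers below are supported in a fixed compact subset of $\RR^N\setminus\{0\}$, so $M_{q,s}(m)\le C\|m\|_{W^s_q}$.

Let $V_\sharp$ be the sum of the $V_i$ with $\bN_i\theta>N_i/q$, and $V_\flat$ the sum of the others. We mark the objects attached to these spaces by the same symbols. Then
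$$s=N_\flat/q+\bN_\sharp\theta .$$
If $V_\sharp=\{0\}$, then $s=N/q$. By duality and interpolation, $\|m\|_\infty$ is at most the norm of $\T_m$ on $L^p(dw)$. So \eqref{eq:main} would give a local embedding of $W^{N/q}_q$ into $L^\infty$, which is false.

Suppose that $V_\sharp\ne\{0\}$, so that $p<2$. Take a nonzero $\chi\in C_c^\infty(V_\sharp\setminus\{0\})$, and $a\in C_c^\infty(V_\flat)$ equal to $1$ near $0$. (If $V_\flat=\{0\}$, the corresponding factors are omitted.) For $\lambda\ge1$ set
$$m_\lambda(\xi)=\lambda^{-\bN_\sharp\theta}a(\lambda\xi_\flat)\chi(\xi_\sharp)e^{i\lambda\|\xi_\sharp\|^2},\qquad g_\lambda=\lambda^{-\bN_\sharp\theta}\F_\sharp^{-1}\big(\chi e^{i\lambda\|\cdot\|^2}\big).$$
We have $\|m_\lambda\|_{W^l_q}\le C_l\lambda^{l-s}$ for all integers $l\ge0$. So the Euclidean Littlewood--Paley pieces $\Delta_jm_\lambda$ satisfy
$$2^{js}\|\Delta_jm_\lambda\|_{L^q(d\xi)}\le C\min\big((2^j/\lambda)^s,\ \lambda/2^j\big).$$
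Let $\lambda_1,\dots,\lambda_n$ be distinct powers of $2$ and $m=\sum_{i\le n}m_{\lambda_i}$. Since $q\ge2$, the Littlewood--Paley and Minkowski inequalities give
\begin{equation}\label{eq:upper}
\|m\|_{W^s_q}\le C\Big(\sum_{j\geq 0}2^{2js}\|\Delta_jm\|^2_{L^q(d\xi)}\Big)^{1/2}\le Cn^{1/2}.
\end{equation}

For $\operatorname{Re}t>0$ we have $\F_\sharp^{-1}(e^{-t\|\cdot\|^2})(\x)=(2t)^{-\bN_\sharp/2}e^{-\|\x\|^2/(4t)}$, which is bounded by $|2t|^{-\bN_\sharp/2}$. Convolve with $\F_\sharp^{-1}\chi$, apply Corollary \ref{coro:Young}, and let $t\to-i\lambda$. This gives $\|g_\lambda\|_\infty\le C\lambda^{-\bN_\sharp/p}$. Also $\|g_\lambda\|_2=\|\chi\|_2\,\lambda^{-\bN_\sharp\theta}$. Hence
$$\|g_\lambda\|_p^p\ge\|g_\lambda\|_2^2\,\|g_\lambda\|_\infty^{p-2}\ge c>0 .$$
As $g_\lambda\to0$ uniformly, splitting the integral over a large ball and its complement shows that
$$\liminf_{\lambda\to\infty}\|h+g_\lambda\|_p^p\ge\|h\|_p^p+c\qquad\text{for every }h\in L^p(dw_\sharp).$$
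So we can choose powers of two $\lambda_1<\lambda_2<\cdots$ with $\|\sum_{i\le n}g_{\lambda_i}\|_p^p\ge cn/2$ for all $n$.

Fix a Schwartz function $f_\sharp$ with $\F_\sharp f_\sharp=1$ on $\supp\chi$. Given $n$, take a Schwartz function $f_\flat\ne0$ such that $a(\lambda_i\,\cdot)=1$ on $\supp\F_\flat f_\flat$ for all $i\le n$. Then
$$\T_m(f_\flat\otimes f_\sharp)=f_\flat\otimes\sum_{i\le n}g_{\lambda_i}.$$
Thus the norm of $\T_m$ on $L^p(dw)$ is at least $c'n^{1/p}$. Since $p<2$, this and \eqref{eq:upper} contradict \eqref{eq:main} for large $n$. \qed

\end{document}
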